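\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bn}{\mathbf n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}

\title[Thermal transpiration and Knudsen pumps]{Thermal transpiration and Knudsen pump solutions to the steady Boltzmann equation at arbitrary temperature ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

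\begin{abstract}
We construct steady solutions to the nonlinear hard sphere Boltzmann equation in slender three-dimensional tubes with diffusely reflecting walls. The ratio of the wall temperatures, the variation of the tube's width, and the Knudsen number are all arbitrary. The solutions are nonnegative and locally unique. As the tube lengthens, they converge to local Maxwellians whose density solves the generalized Reynolds equation of rarefied gas dynamics. This justifies the thermomolecular pressure law in closed tubes and proves the existence of Knudsen pumps, in which a wall at rest drives a steady circulation around a ring. The proof lifts a solution of the limiting ODE to the kinetic equation by means of a Liouville theorem in straight tubes and estimates that are uniform in the slenderness.
\end{abstract}
\maketitle

\section{Introduction}

A rarefied gas in an unevenly heated tube is set in motion by the temperature of the wall alone. This effect, thermal transpiration, was described by Reynolds~\cite{Rey} and Maxwell~\cite{Max} in 1879. In a closed tube it maintains a pressure difference between the ends, and Knudsen~\cite{Kn} found that at low density the pressure is proportional to the square root of the temperature. He also used tubes of varying width to build a compressor with no moving parts. The Navier--Stokes equations with no-slip walls predict neither effect.

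The accepted description of these devices is an ODE for the pressure, obtained from the Boltzmann equation by a formal expansion in the slenderness of the tube. The ODE is nonlinear, and it is used with temperature ratios far from one. The perturbative theory of the steady Boltzmann equation, on the other hand, requires a nearly isothermal wall. It does not provide the solutions that the expansion is meant to approximate.

In this paper we construct these solutions and justify the ODE. The only small quantity is the ratio of the width of the tube to its length.

\subsection{The steady Boltzmann equation in a slender tube}

Let $\Omega\subset\R^3$ be a smooth domain with outward normal $\bn$ and wall temperature $T$. Write $\gamma_-=\{(z,v)\in\partial\Omega\times\R^3:v\cdot\bn<0\}$ and
\[
m_T(v)=(2\pi T)^{-3/2}e^{-|v|^2/2T},\qquad W_T=(2\pi/T)^{1/2}m_T,\qquad \Gamma F=\int_{v\cdot\bn>0}F\,v\cdot\bn\,dv .
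\]
Note that $\Gamma W_T=1$. Given a mean density $\bar\rho>0$, we seek $F:\Omega\times\R^3\to\R$ such that
\begin{equation}\label{B}
v\cdot\nabla_zF=Q(F,F)\ \text{ in }\Omega\times\R^3,\qquad F=W_T\Gamma F\ \text{ on }\gamma_-,\qquad \int_\Omega\int_{\R^3} F=\bar\rho|\Omega| .
\end{equation}
The hard sphere collision operator is $Q(f,g)=Q^+(f,g)-\frac12f\nu(g)-\frac12g\nu(f)$, where
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|f(v')g(v_*')\,d\omega\,dv_*,\qquad \nu(g)(v)=2\pi\int_{\R^3}|v-v_*|g(v_*)\,dv_*,
\]
and $v-v'=v_*'-v_*=((v-v_*)\cdot\omega)\omega$. For hard spheres $Q^+$ is symmetric in its two arguments. In these units the mean free path is comparable to the inverse of the density.

Our domains are built from the following data:
\begin{itemize}
\item a bounded, connected, smooth domain $D\subset\R^2$;
\item a set $I$, which is either a circle $\R/\ell\mathbb Z$ or an interval $[0,\ell]$;
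\item a smooth embedded unit speed curve $\mathbf c:I\to\R^3$, with a smooth orthonormal frame $e_1=\mathbf c',e_2,e_3$;
\item smooth functions $R,T:I\to(0,\infty)$.
\end{itemize}
For small $\ep>0$ we set
\begin{equation}\label{tube}
\Omega_\ep=\{\ep^{-1}\mathbf c(x)+R(x)(y_2e_2(x)+y_3e_3(x)):x\in I,\ (y_2,y_3)\in D\}.
\end{equation}
When $I$ is a circle we call $\Omega_\ep$ a \emph{ring}. When $I$ is an interval, we assume that the frame, $R$, and $T$ are constant near the endpoints. We then add to \eqref{tube} a bounded cap at each end, independent of $\ep$, so that $\Omega_\ep$ is smooth and connected, and we call it a \emph{closed tube}. No convexity is assumed.

Formula \eqref{tube} defines the slow coordinate $x=x(z)$, which we extend to the caps by its endpoint values. Functions on $I$ are thereby regarded as functions on $\overline{\Omega_\ep}$. In particular, the wall temperature is $T(x(z))$.

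\subsection{Survey of previous work}

The formal theory of slender rarefied flows is presented in the book of Sone~\cite{Sone} and the review of Sharipov and Seleznev~\cite{SS}. Fukui and Kaneko~\cite{FK} derived the lubrication version of the limiting equation. Sone, Waniguchi, and Aoki~\cite{SWA} computed one-way flows in periodic channels. Aoki and Degond~\cite{AD} and Aoki, Degond, Takata, and Yoshida~\cite{ADTY} derived diffusion models for Knudsen compressors.

The rigorous results closest to ours concern linear equations. Chen, Chen, Liu, and Sone~\cite{CCLS} analyzed thermal transpiration for the linearized Boltzmann equation in a straight geometry with a constant temperature gradient. Babovsky, Bardos, and P\l atkowski~\cite{BBP} obtained a diffusion limit for a collisionless gas in a thin domain.

For the nonlinear problem \eqref{B}, existence goes back to Guiraud~\cite{Gui}. Esposito, Guo, Kim, and Marra~\cite{EGKM} proved existence, local uniqueness, and stability in general bounded domains, and Duan, Huang, Wang, and Zhang~\cite{DHWZ} treated soft potentials. Esposito, Guo, Marra, and Wu~\cite{EGMW} justified the ghost effect in the continuum limit. All of these works assume that the wall temperature has small oscillation. Arkeryd and Nouri constructed large $L^1$ solutions in a one-dimensional slab~\cite{AN1} and, for given inflow and a kernel truncated at small velocities, in higher dimensions~\cite{AN2}. Reduction to an ODE also underlies the construction of shock profiles by Caflisch and Nicolaenko~\cite{CN} and by Duan, Li, and Zhang~\cite{DLZ}, where the amplitude is small.

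We know of no earlier derivation of the slender tube equation from the nonlinear Boltzmann equation, and of no earlier proof that a Knudsen pump exists for it. Nor do we know of an earlier construction of bounded, locally unique solutions to \eqref{B} in three dimensions at arbitrary temperature ratio and Knudsen number.

\subsection{Formal reduction to the Reynolds equation}\label{s:formal}

Write $v=(v_1,\hat v)$, $\mu=m_1$, and $\sL h=-2\mu^{-1}Q(\mu,\mu h)$. For $\delta>0$ let $h_P$ and $h_T$ be the solutions, odd in $v_1$ and with zero inflow, of
\begin{equation}\label{cell}
\hat v\cdot\nabla_yh_\bullet+\delta\sL h_\bullet=\phi_\bullet\ \text{ in }D\times\R^3,\qquad \phi_P=v_1,\quad \phi_T=\tfrac12v_1(|v|^2-5).
\end{equation}
They are constructed in Section~\ref{s:coef}. With $(\cdot,\cdot)$ the inner product of $L^2(D\times\R^3;\mu\,dy\,dv)$, we define
\[
\Lambda_P(\delta)=(\phi_P,h_P),\qquad \Lambda_T(\delta)=-(\phi_P,h_T),\qquad \beta=\Lambda_T/\Lambda_P .
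\]
Suppose that $F=\rho(x)m_{T(x)}+\ep F_1+\cdots$, and let $p=\rho T$. At order $\ep$ one finds on each cross section
\begin{equation}\label{F1}
F_1(y,v)=-R\rho\, m_T(v)\big((\log p)'h_P+(\log T)'h_T\big)\big(y/R,v/\sqrt T\big),\qquad \delta=R\rho .
\end{equation}
The mass flux of $F_1$ must be the same through every section. This gives the generalized Reynolds equation
\begin{equation}\label{Re}
\cJ(x,\rho,\rho'):=-R^3\rho\sqrt T\big(\Lambda_P(R\rho)(\log p)'-\Lambda_T(R\rho)(\log T)'\big)=j,\qquad \int_IR^2\rho=\bar\rho\int_IR^2 .
\end{equation}
The constant $j$ is an unknown for a ring, and $j=0$ for a closed tube.

\subsection{Statement of the main results and discussion}

Fix $k>10$ and let $\|f\|=\|\br v^kf\|_{L^\infty}$, where $\br v=(1+|v|^2)^{1/2}$. We write $J(F)$ for the mass flux through a cross section in the direction $e_1$.

\begin{introthm}[Steady flows in slender tubes; proved in Section~\ref{s:concl}]\label{main}
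Fix a ring or a closed tube as above, and fix $\bar\rho>0$. Then \eqref{Re} has a unique solution $(\rho,j)$ with $\rho>0$. Set $M=\rho\,m_T$. There exist $c_0,\ep_0,C>0$ such that the following hold for $0<\ep<\ep_0$.
\begin{enumerate}
\item Problem \eqref{B} in $\Omega_\ep$ has exactly one solution $F_\ep$ with $\|F_\ep-M\|\le c_0$.
\item $F_\ep\ge0$.
\item There is $\rho_\ep\in C^1(I)$ with $\|F_\ep-\rho_\ep m_T\|\le C\ep$.
\item As $\ep\to0$ we have $\rho_\ep\to\rho$ in $C^1(I)$ and $\ep^{-1}J(F_\ep)\to j$.
\end{enumerate}
\end{introthm}

The radius $c_0$ does not depend on $\ep$. The first corollary describes the pressure in a closed tube.

\begin{introcor}[The thermomolecular pressure law]\label{c:law}
For a closed tube, the pressure $\frac13\int|v|^2F_\ep\,dv$ converges uniformly as $\ep\to0$ to a solution of
\[
(\log p)'=\beta(Rp/T)(\log T)'.
\]
The ratio $p(\ell)/p(0)$ tends to $(T(\ell)/T(0))^{1/2}$ as $\bar\rho\to0$, and to $1$ as $\bar\rho\to\infty$.
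\end{introcor}

The second corollary produces a steady circulation with no external force and no moving wall.

\begin{introcor}[Existence of Knudsen pumps]\label{c:pump}
For a ring, $j$ has the sign of $\int_I\beta(R\rho)(\log T)'\,dx$. For every nonconstant $T$ and every $\bar\rho>0$ there is a width profile $R$ for which $j>0$. For this profile, $J(F_\ep)\ge\ep j/2>0$ for all small $\ep$.
\end{introcor}

These results have limits. Existence at large temperature ratio in a domain that is not slender is not addressed. Uniqueness is local, and we prove neither dynamical stability nor a rate in the fourth item. We do not determine the sign of $\beta(\delta)$ except for small $\delta$, and the proofs do not need it.

Our strategy comes from the construction of viscous bores by Stevenson and Tice~\cite{ST}. They solve the ODE that governs a thin layer, regard its solution as the germ of a PDE solution, and split the unknown into a slow part and a residual. Their key observation is that some linear terms in the residual equation are too large to be perturbative, and that these can be transferred to the ODE. The same obstruction appears here. The inverse of the linearized Boltzmann operator has size $\ep^{-1}$, because the density can vary slowly along the tube. Hence the terms $v\cdot\nabla m_T$ and $\ep Q(F_1,\cdot)$, although of size $\ep$, act on the density at order one. We transfer both to the ODE, where they form the zeroth order coefficient of the linearization of \eqref{Re}.

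The implementation differs from that of~\cite{ST}, and none of the results of that paper are used. An explicit expansion would require derivatives of $F_1$ across the tube, and these are singular at grazing velocities. We argue instead by compactness, in the manner of Avellaneda and Lin~\cite{AL}. Seen from any of its points, a solution converges to a solution of a linear problem in a straight tube. A Liouville theorem identifies this limit and relates its density gradient to its flux.

We use polynomial velocity weights, so that Maxwellians of very different temperatures belong to one space. The associated splitting of the collision operator is due to Caflisch~\cite{Caf}, Gualdani, Mischler, and Mouhot~\cite{GMM}, and Briant and Guo~\cite{BG}. The gain of compactness from iterating Duhamel's formula goes back to Vidav~\cite{Vid} and, with walls, to Guo~\cite{Guo}. We prove the versions that we need.

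Section~\ref{s:ode} solves the ODE. Section~\ref{s:lin} develops the linear theory in tubes. Section~\ref{s:slow} proves the uniform estimates, and Section~\ref{s:ex} constructs the solutions.

\subsection{Notation conventions}\label{s:not}

All functions are real valued. Set $w=\br v^{-k}$. The space $\bX$ has norm $\|f\|$, and $\bY$ has norm $\|\br v^{-1}g\|$. The space $\bZ$ consists of pairs $(g,b)$ with $g\in\bY$ and $b/w\in L^\infty(\gamma_-)$. We let $\bD=\{f\in\bX:v\cdot\nabla f\in\bY\}$, with the graph norm.

We use the following standard facts, for which see~\cite{CIP}. Elements of $\bD$ are absolutely continuous along almost every characteristic. They have traces bounded by $\|f\|w$ and satisfy Green's formula. The operator $\sL=\nu(\mu)-\sK$ is self-adjoint and nonnegative on $L^2(\mu\,dv)$, and $\sK$ is compact. The kernel of $\sL$ is spanned by $1,v_1,v_2,v_3,|v|^2$, and $\sL$ has a spectral gap on the orthogonal complement. Finally, $\int Q(f,g)\,dv=0$ and $Q(m_T,m_T)=0$.

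\section{Analysis of the Reynolds equation}\label{s:ode}

In this section we use three properties of the coefficients. They are proved independently in Proposition~\ref{p:coef}:
\begin{equation}\label{coef}
\Lambda_P,\Lambda_T\in C^\infty(0,\infty)\text{ with }\Lambda_P>0,\qquad \lim_{\delta\to0}\beta(\delta)=\tfrac12,\qquad |\beta(\delta)|\le C/\delta .
\end{equation}
In particular $\beta$ is bounded. With $\kappa(x,\rho)=R^3\sqrt T\Lambda_P(R\rho)>0$, the ODE in \eqref{Re} reads
\begin{equation}\label{Re2}
(\log p)'=\beta(R\rho)(\log T)'-\frac{j}{\rho\kappa}.
\end{equation}

Uniqueness and nondegeneracy both follow from one observation.

\begin{lem}[Nondegeneracy]\label{l:sign}
Suppose that $N\in C^1(I)$ and $\lambda\in\R$ satisfy $N'=aN-\lambda d$ and $\int_IR^2N=0$, where $a,d$ are continuous and $d>0$. If $I$ is an interval, suppose also that $\lambda=0$. Then $N=0$ and $\lambda=0$.
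\end{lem}
\begin{proof}
The function $N$ has a zero. If $\lambda\ne0$, then $I$ is a circle and $N'$ has the same strict sign at every zero of $N$, which is impossible. Thus $\lambda=0$, and $N=0$ by uniqueness for linear ODEs.
\end{proof}

We will deform the wall temperature to a constant through the family $T_s=T^s$, $s\in[0,1]$.

\begin{prop}[The germs]\label{p:ode}
For each $s\in[0,1]$, problem \eqref{Re} with temperature $T_s$ has a unique solution $(\rho_s,j_s)$ with $0<\rho_s\in C^1(I)$. It is smooth in $x$ and $s$. Moreover $C^{-1}\bar\rho\le\rho_s\le C\bar\rho$, where $C$ depends only on $D$ and $T$.
\end{prop}
\begin{proof}
The last term of \eqref{Re2} has constant sign. For a closed tube it vanishes, and for a ring integration gives
\begin{equation}\label{jid}
j\int_I\frac{dx}{\rho\kappa}=\int_I\beta(R\rho)(\log T_s)'\,dx .
\end{equation}
In both cases $\int_I|(\log p)'|\le2\sup|\beta|\int_I|(\log T)'|$. Together with the mass constraint, this gives the stated bounds on $\rho$. Then \eqref{jid} bounds $j$.

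The difference of two solutions satisfies the hypotheses of Lemma~\ref{l:sign}, with $\lambda$ the difference of the fluxes. This gives uniqueness.

For existence, regard \eqref{Re} as a shooting problem. For a closed tube the unknown is $\rho(0)$ and the condition is the mass constraint. For a ring the unknowns are $(\rho(0),j)$ and we add the condition of periodicity. By Lemma~\ref{l:sign}, the Jacobian is invertible at every solution. The set of $s$ for which a solution exists is therefore open. It is closed by the bounds above, and it contains $s=0$, where $(\rho,j)=(\bar\rho,0)$. Smoothness follows from the implicit function theorem.
\end{proof}

\section{The linearized Boltzmann equation in tubes}\label{s:lin}

In this section $\rho$ and $T$ are positive \emph{constants}. We write $m=m_T$, $W=W_T$, and $\nu=\nu(\rho m)$. Then $\nu$ is comparable to $\br v$, and $\nu\ge2\pi\rho|v|$ by Jensen's inequality. We also write
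\[
2Q(\rho m,f)=\cK f-\nu f,\qquad \cK f=2\rho\, Q^+(f,m)-\rho\, m\,\nu(f).
\]
Our object of study is the \emph{frozen problem}
\begin{equation}\label{fr}
v\cdot\nabla f+\nu f=t\cK f+g\ \text{ in }\Omega\times\R^3,\qquad f=tW\Gamma f+b\ \text{ on }\gamma_- .
\end{equation}
The parameter $t\in[0,1]$ equals $1$ unless we say otherwise. The domain $\Omega$ is smooth and connected. It is either bounded, or a straight tube $\R\times D_0$, or a half of such a tube closed by a cap. Here $D_0$ is a dilate of $D$.

\subsection{Kinetic toolbox}

We begin with estimates in the velocity variable.

\begin{lem}[Collision estimates]\label{l:coll}
The following hold.
\begin{enumerate}
\item $Q^+(w,w)+w\nu(w)\le C\br vw$. Hence $\|Q(f,g)\|_{\bY}\le C\|f\|\|g\|$.
\item There is $V>0$, locally uniform in $T$, such that for $|v|\ge V$ and $\varpi\in\{w,m^{3/4}\}$,
\[
2Q^+(\varpi,m)+m\,\nu(\varpi)\le\tfrac12\nu(m)\varpi .
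\]
\item For $\chi\in C_c^\infty(\R^3)$, the operator $\chi\cK$ is a limit, in the operator norm of $\bX$, of finite sums of operators $f\mapsto a(v)\int \psi f\,dv$ with $a,\psi\in C_c(\R^3)$.
\end{enumerate}
\end{lem}
\begin{proof}
For fixed $\omega$, write $v_*=v-r\omega-u$ with $r\in\R$ and $u\perp\omega$. This gives Carleman's formula
\begin{equation}\label{Carl}
Q^+(f,g)(v)=\int_{\mathbb S^2}\Big(\int_\R|r|f(v-r\omega)\,dr\Big)\Big(\int_{\omega^\perp}g(v-u)\,du\Big)d\omega .
\end{equation}
Let $\xi=v\cdot\omega$ and $\eta=(|v|^2-\xi^2)^{1/2}$. On functions of $\xi$ we have $d\omega=2\pi\,d\xi/|v|$, with $|\xi|\le|v|$. For $f=w$ and $f=m^{3/4}$, the first factor in \eqref{Carl} is at most
\[
\frac{2}{k-2}\br\eta^{2-k}+C|\xi|\br\eta^{1-k}\qquad\text{and}\qquad C\br\xi e^{3\xi^2/8T}m^{3/4}(v),
\]
respectively. The second factor is at most $C\br\xi^{2-k}$ for $g=w$, and equals $(2\pi T)^{-1/2}e^{-\xi^2/2T}$ for $g=m$.

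For the first item we may assume $|v|\ge1$. Where $|\xi|\le|v|/2$ we have $\br\eta\ge c\br v$, and we integrate in $\xi$. Elsewhere we have $\br\xi\ge c\br v$, and we integrate in $\eta$ using $|\xi|\,d\xi=\eta\,d\eta$ in absolute value. Each region contributes at most $C\br v^{1-k}$. Also $\nu(w)\le C\br v$.

For the second item, use $\br v\le\br\xi\br\eta$ and dominated convergence to obtain
\[
\limsup_{|v|\to\infty}\br v^{k-1}\,2Q^+(w,m)\le\frac{8\pi}{k-2}<\pi .
\]
The bounds above also give $Q^+(m^{3/4},m)\le Cm^{3/4}/|v|$. The terms $m\nu(\varpi)$ are negligible for large $|v|$. Since $\nu(m)\ge2\pi|v|$, the claim follows.

Finally, \eqref{Carl} shows that $\cK$ has an integral kernel $\mathsf k(v,u)$, continuous off the diagonal and bounded by $C(|v-u|^{-1}+|v-u|)$. So $v\mapsto\mathsf k(v,\cdot)w$ is continuous into $L^1(\R^3)$. A partition of unity in $v$ gives the third item.
\end{proof}

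Fix $\chi\in C_c^\infty(\R^3;[0,1])$ equal to $1$ for $|v|\le V$, and set $A=\chi\cK$ and $B=(1-\chi)\cK$. Let $\tau(z,v)$ be the first time at which $z-rv$, $r>0$, leaves $\Omega$. Define
\[
Sg(z,v)=\int_0^\tau e^{-\nu r}g(z-rv,v)\,dr,\qquad Eb(z,v)=e^{-\nu\tau}b(z-\tau v,v).
\]
We call $f$ and $(g,b)$ \emph{tempered} if $|f|+\br v^{-1}|g|+|b|\le C\br z^2w$. For sequences, $C$ must be uniform. Local uniform convergence is always understood with these same velocity weights. For tempered functions, \eqref{fr} is equivalent to
\begin{equation}\label{Duh}
f=tSBf+S(tAf+g)+E(tW\Gamma f+b).
\end{equation}

For $\varpi\in\{w,m^{3/4}\}$, let $\|f\|_\varpi=\|e^{-\rho|z|}f/\varpi\|_{L^\infty}$. Since $\rho|v|\le\nu/3$, the operator $E$ has norm at most $1$ and the operator $S\nu$ has norm at most $3/2$ in these norms. By the second item of Lemma~\ref{l:coll},
\begin{equation}\label{SB}
\|SBf\|_\varpi\le\tfrac34\|f\|_\varpi .
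\end{equation}

\begin{lem}[Gaussian tails and dissipation]\label{l:gauss}
Let $f$ be a tempered solution to \eqref{fr} with $b=0$. The following hold.
\begin{enumerate}
\item If $|g|\le C_0\br vm^{3/4}$, then $\|f\|_{m^{3/4}}\le C(C_0+\|f\|_w)$, with $C$ independent of $\Omega$.
\item Let $g=0$, and set $\mathfrak d(f)=-2\int Q(\rho m,f)f\,m^{-1}dv\ge0$. For $0\le\eta\in C^1_c(\R^3)$,
\begin{equation}\label{en}
\int_\Omega\eta\,\mathfrak d(f)\,dz\le\frac12\int_\Omega\int_{\R^3}(v\cdot\nabla\eta)f^2m^{-1}\,dv\,dz .
\end{equation}
\item If $g=0$ and $\mathfrak d(f)=0$, then $f$ is a constant multiple of $m$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $Af$ has compact support in $v$, and $W$ is a multiple of $m$. So the last two terms of \eqref{Duh} satisfy the bound in the first item. By \eqref{SB}, the Neumann series for $(1-SB)^{-1}$ converges in both norms. This proves the first item.

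We may now multiply \eqref{fr} by $\eta f/m$ and integrate. The boundary condition and the Cauchy--Schwarz inequality give $\int f^2m^{-1}v\cdot\bn\,dv\ge0$ on $\partial\Omega$, and \eqref{en} follows.

If $\mathfrak d(f)=0$, then $f/m$ is a polynomial in $v$ for almost every $z$, and $v\cdot\nabla f=0$. In our domains $\tau<\infty$ almost everywhere, so $f=W\cdot(\Gamma f)(z-\tau v)$. Hence $f/m$ depends on $v$ only through $v/|v|$. A polynomial with this property is constant, so $f=a(z)m$. The equation then gives $\nabla a=0$.
\end{proof}

\subsection{Compactness and solvability}

We write $\Omega_i\to\Omega$ if, on each ball, $\Omega_i$ is the image of $\Omega$ under diffeomorphisms that tend to the identity in $C^2$. We use these maps to identify the boundaries, and we extend functions on $\Omega_i$ by zero. The symbol $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$ on bounded sets.

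\begin{prop}[Compactness]\label{p:comp}
Fix $t\in[0,1]$. Let $\Omega_i\to\Omega$, and let $f_i$ be a tempered sequence of solutions to \eqref{fr} in $\Omega_i$ with tempered data $(g_i,b_i)\rightharpoonup(g,b)$. The following hold.
\begin{enumerate}
\item Along a subsequence, $f_i\rightharpoonup f$ and $\Gamma f_i\rightharpoonup\Gamma f$, where $f$ solves \eqref{fr} in $\Omega$ with data $(g,b)$.
\item If $f_i\rightharpoonup0$ and $(g_i,b_i)\to0$ locally uniformly, then $f_i\to0$ locally uniformly.
\end{enumerate}
\end{prop}
\begin{proof}
For the first item, extract weak limits of $f_i$ and of its traces, and pass to the limit in Green's formula. The normals and surface measures converge locally uniformly, and $\cK$ is an integral operator. So the limit solves the equation, and its trace is the limit of the traces.

We divide the proof of the second item into steps. By the first item, $\varphi_i=\Gamma f_i\rightharpoonup0$. To prove local uniform convergence it suffices to test along sequences $z_i\to z$ of points at which \eqref{Duh} holds for almost every $v$.

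\emph{Step 1 -- Exit times:} Apply Sard's theorem to the map $z'\mapsto(z-z')/|z-z'|$ from $\partial\Omega\setminus\{z\}$ to $\mathbb S^2$. For almost every $v$, the ray $\{z-rv:r\ge0\}$ is transverse to $\partial\Omega$ wherever it meets it. For such $v$ we have $\tau_i(z_i,v)\to\tau(z,v)$. Here $\tau(z,v)=0$ when $(z,v)\in\gamma_-$.

\emph{Step 2 -- Interior contributions:} Let $\psi_i\to\psi$ uniformly, where these are continuous functions of $v$ supported in a fixed ball. We claim that
\begin{equation}\label{claim}
\int\psi_i(v)(S\cK f_i)(z_i,v)\,dv\to0 .
\end{equation}
By the third item of Lemma~\ref{l:coll}, we may replace $\cK f_i$ by $a(v)h_i(z)$, where $a\in C_c(\R^3)$, $h_i\rightharpoonup0$, and $|h_i|\le C\br z^2$. The integral is then
\[
\int_{\R^3}\int_0^\infty\psi_i(v)a(v)e^{-\nu r}\mathbf 1_{r<\tau_i(z_i,v)}\;h_i(z_i-rv)\,dr\,dv .
\]
By Step 1, the factor multiplying $h_i$ converges in $L^1(\br r^2dr\,dv)$. Its push-forward under $(r,v)\mapsto z_i-rv$ therefore has a density that converges in $L^1(\br{z'}^2dz')$. Pairing this density with $h_i$ proves \eqref{claim}.

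\emph{Step 3 -- Wall contributions:} Let $z_i\in\partial\Omega_i$. Changing variables from the direction of $v$ to the exit point gives $\Gamma E(W\varphi_i)(z_i)=\int_{\partial\Omega_i}\mathsf k_i\varphi_i\,dS$. With $d=|z_i-z'|$ and $\omega=(z_i-z')/d$, the kernel is
\[
\mathsf k_i(z')=\mathbf 1_{\{z'\text{ visible from }z_i\}}\frac{|\bn(z_i)\cdot\omega|\,|\bn(z')\cdot\omega|}{d^2}\int_0^\infty W(r\omega)e^{-\nu(r\omega)d/r}r^3\,dr .
\]
Since $e^{-\nu\tau}\le e^{-2\pi\rho d}$, the contribution of large $d$ is uniformly small. On bounded sets both normal factors are $O(d)$, so $\mathsf k_i$ is uniformly bounded.

The kernels also converge almost everywhere. Indeed, they tend to zero where a normal factor vanishes in the limit. Almost every other $z'$ lies on one of the transverse rays of Step 1, and there the visibility indicator is eventually constant. Hence $\Gamma E(W\varphi_i)(z_i)\to0$.

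\emph{Step 4 -- Conclusion:} Apply $\Gamma$ to \eqref{Duh}. Large velocities contribute uniformly little, so Steps 2 and 3 show that $\varphi_i\to0$ locally uniformly. Therefore $E(tW\varphi_i+b_i)+Sg_i\to0$ locally uniformly. Now \eqref{claim} shows that $\int\psi f_i\,dv\to0$ locally uniformly for every $\psi\in C_c(\R^3)$. By Lemma~\ref{l:coll}, the same is true of $Af_i$.

For tempered sequences, local uniform convergence implies convergence in $\|\cdot\|_w$. So \eqref{Duh} and \eqref{SB} give $\|f_i\|_w\le\frac34\|f_i\|_w+o(1)$.
\end{proof}

We next solve the frozen problem on compact domains.

\begin{prop}[Fredholm alternative]\label{p:fred}
Let $\Omega$ be bounded, or let $\Omega=(\R/\mathbb Z)\times D_0$. For $(g,b)\in\bZ$, problem \eqref{fr} has a solution in $\bD$ if and only if
\[
\int_\Omega\int_{\R^3} g+\int_{\gamma_-}b\,|v\cdot\bn|=0 .
\]
The solution is unique up to a constant multiple of $m$.
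\end{prop}
\begin{proof}
Let $\cL^t:\bD\to\bZ$ be the map $f\mapsto(g,b)$ defined by \eqref{fr}. Suppose that $f_i$ is bounded in $\bD$ and $\cL^tf_i\to0$. By Proposition~\ref{p:comp}, a subsequence converges weakly to some $f\in\ker\cL^t$. The second item of that proposition, applied to $f_i-f$, gives convergence in $\bX$, and the equation gives convergence in $\bD$. Hence $\cL^t$ has finite dimensional kernel and closed range.

The index is constant along a norm continuous path of such operators \cite[Theorem IV.5.17]{Kato}. Since $\cL^0$ is bijective by \eqref{Duh}, the operator $\cL^1$ has index zero. By Lemma~\ref{l:gauss} with $\eta=1$, its kernel is spanned by $m$. Its range thus has codimension one, and conservation of mass identifies the range.
\end{proof}

Let $\sigma\in\bY$ be independent of $z_1$ and satisfy $\int\sigma\,dv=0$. We denote by $G\sigma$ the solution of zero total mass on $(\R/\mathbb Z)\times D_0$ with data $(\sigma,0)$. By uniqueness it is independent of $z_1$, and it is odd in $v_1$ if $\sigma$ is. The operator $\cL^1$ is affine in $\rho$, so $G$ depends smoothly on $\rho$.

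\subsection{The transport coefficients}\label{s:coef}

Take $D_0=D$, $T=1$, and $\rho=\delta$. Then $h_\bullet=\mu^{-1}G(\mu\phi_\bullet)$ solves \eqref{cell}. It is odd in $v_1$, so it has zero inflow. By Lemma~\ref{l:gauss}, it belongs to $L^2(\br v^2\mu\,dy\,dv)$.

\begin{prop}[Properties of the coefficients]\label{p:coef}
The assertions \eqref{coef} hold.
\end{prop}
\begin{proof}
Smoothness follows from that of $G$. In this proof $|\cdot|_2$ is the norm associated with $(\cdot,\cdot)$, and $h^\perp$ is the part of $h$ orthogonal to $\ker\sL$.

\emph{Step 1 -- Positivity and large $\delta$:} The energy identity for \eqref{cell} and the spectral gap give $\Lambda_P\ge c\delta|h_P^\perp|_2^2$. Test the equation for $h_P$ with $\eta(y)v_1$, where $\eta\in C_c^\infty(D)$ has integral one. This yields $1=-(h_P,v_1\hat v\cdot\nabla\eta)$. Since $v_1\hat v\perp\ker\sL$, we obtain $|h_P^\perp|_2\ge c$. In particular $\Lambda_P>0$.

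The function $h_P(y,v_1,-\hat v)$ solves the adjoint problem with source $\phi_P$. Pairing it with the equation for $h_T$ gives the Onsager relation $(\phi_P,h_T)=(\phi_T,h_P)$. Since $\phi_T\perp\ker\sL$, we have $|\Lambda_T|\le C|h_P^\perp|_2$. Therefore $|\beta|\le C/(\delta|h_P^\perp|_2)\le C/\delta$.

\emph{Step 2 -- Small $\delta$:} We have $h_\bullet=S\phi_\bullet+\delta S\sK h_\bullet$. For fixed $v$, the operator $S$ has norm on $L^2(D)$ at most
\[
q_\delta(v)=C\min\{|\hat v|^{-1},\delta^{-1}\}.
\]
The multipliers $\delta q_\delta$ are uniformly bounded and tend to zero almost everywhere. Since $\sK$ is compact, $\delta q_\delta\sK\to0$ in norm, and hence $\delta S\sK\to0$ in norm. Direct integration gives $|S\phi_\bullet|_2+|S^*\phi_\bullet|_2\le C|\log\delta|^{1/2}$. Thus $|h_\bullet|_2\le C|\log\delta|^{1/2}$, and by dominated convergence
\[
(\phi_P,h_\bullet)=(\phi_P,S\phi_\bullet)+O(\delta|\log\delta|)\to(\phi_P,\tau\phi_\bullet).
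\]
The function $u(v)=v_1^2\int_D\tau\,dy$ is homogeneous of degree one, so $\int u|v|^2\mu=4\int u\mu$. It follows that $(\phi_P,\tau\phi_T)=-\frac12(\phi_P,\tau\phi_P)$, and so $\beta\to\frac12$.
\end{proof}

Now let $D_0=RD$, and write $J(f)=\int_{D_0}\int v_1f$. Rescaling $y$ by $R$ and $v$ by $\sqrt T$ gives
\begin{equation}\label{scale}
J(G(v_1m))=\kappa,\qquad F_1=-G\big(v_1(\rho'm+\rho\,\partial_xm)\big),\qquad J(F_1)=\cJ(x,\rho,\rho').
\end{equation}
Here $F_1$ is the function \eqref{F1}, $\partial_xm=T'\partial_Tm_T$, and all coefficients are evaluated at a point $x$. Differentiating the equation for $F_1$ in $\rho$, with $\rho'$ held fixed, we also obtain
\begin{equation}\label{dJ}
\partial_\rho\cJ=J\big(G(-v_1\partial_xm+2Q(m,F_1))\big).
\end{equation}

\subsection{A Liouville theorem}

We say that $f$ has \emph{bounded oscillation} on a straight or capped tube if there are constants $C$ and $a_r$, $r\in\R$, such that $|f-a_rm|\le C\br{z_1-r}w$.

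\begin{prop}[Liouville theorem]\label{p:liou}
Let $f$ have bounded oscillation and solve \eqref{fr} with data $(\sigma,0)$. The following hold.
\begin{enumerate}
\item If $\Omega$ is a capped half tube and $\sigma=0$, then $f=am$ for a constant $a$.
\item If $\Omega=\R\times D_0$ and $\sigma$ is as in the definition of $G$, then for a constant $a$,
\[
f=am+\alpha\big(z_1m-G(v_1m)\big)+G\sigma,\qquad\text{where}\quad -\kappa\alpha+J(G\sigma)=J(f).
\]
\end{enumerate}
\end{prop}
\begin{proof}
By conservation of mass, the flux is the same through all sections. In the first case it is zero. In the second case the displayed function is a solution with bounded oscillation and the same flux as $f$, and we subtract it. So in both cases we may assume that $\sigma=0$ and $J(f)=0$.

For $r$ tending to an end of the tube, let $f_r=f(\cdot+re_1)-a_rm$. By Lemma~\ref{l:gauss}, $|f_r|\le Ce^{\rho|z|}m^{3/4}$ with $C$ independent of $r$. Apply \eqref{en} with a cutoff $\eta(z_1)$ that falls from $1$ to $0$ across a unit interval, located at $r$ for each end. The contribution of such an interval to the right side is unchanged when $f$ is replaced by $f-a_rm$, because $J(f)=0$ and $\int v_1m\,dv=0$. It therefore equals
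\begin{equation}\label{edge}
\frac12\int\int\eta'(z_1+r)\,v_1f_r^2m^{-1}\,dv\,dz,
\end{equation}
which is bounded uniformly in $r$. Hence $\int_\Omega\mathfrak d(f)<\infty$.

By Proposition~\ref{p:comp}, a subsequence of the $f_r$ converges weakly to a solution $f_\infty$ of the homogeneous problem on the straight tube. The total dissipation of $f$ is finite, so $\mathfrak d(f_r)\to0$ in $L^1_{\rm loc}$. By the spectral gap, $\mathfrak d(f_\infty)=0$. Lemma~\ref{l:gauss} gives $f_\infty=am$.

The second item of Proposition~\ref{p:comp}, applied to $f_r-am$, shows that the convergence is locally uniform. By dominated convergence, \eqref{edge} tends to a multiple of $\int v_1m\,dv=0$. Thus $\mathfrak d(f)=0$, and Lemma~\ref{l:gauss} completes the proof.
\end{proof}

\section{The slow and residual parts of a solution}\label{s:slow}

We return to $\Omega_\ep$, with wall temperature $T_s$. From now on $m=m_{T_s(x(z))}$ and $W_s=W_{T_s(x(z))}$ vary along the tube, and $M_s=\rho_sm$. All constants are uniform in $s\in[0,1]$.

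\subsection{Decomposition and the slow limit}

Fix $0\le\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)>0$ and $\int\zeta=1$. For $x\in I$, let $\zeta_x(z)=\zeta((x(z)-x)/\ep)$. The slow part of $f\in\bX$ is its density averaged over about one width of the tube:
\[
n_f(x)=\Big(\int_{\Omega_\ep}\zeta_x\,dz\Big)^{-1}\int_{\Omega_\ep}\int_{\R^3}\zeta_xf\,dv\,dz .
\]
We measure the slow part and the residual on different scales by setting
\begin{equation}\label{norm}
[f]=\ep\|n_f\|_{C^1(I)}+\|f-n_fm\|.\qquad\text{Then}\qquad c[f]\le\|f\|\le C\ep^{-1}[f].
\end{equation}

Let $\bD_0$ be the set of $f\in\bD$ for which $\int vf\,dv$ is divergence free and tangent to the wall. Let $\bZ_0$ be the set of $(g,b)\in\bZ$ with $\int g\,dv=0$ and $\int_{v\cdot\bn<0}b|v\cdot\bn|\,dv=0$ almost everywhere. For $P\in\bX$ we define
\[
\cL_{P,s}f=\big(v\cdot\nabla f-2Q(P,f),\ f|_{\gamma_-}-W_s\Gamma f\big).
\]
Then $f\in\bD$ belongs to $\bD_0$ if and only if $\cL_{P,s}f\in\bZ_0$. Solutions of \eqref{B} in $\bX$ belong to $\bD_0$. For $f\in\bD_0$ the flux is
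\[
J(f)=\ep^{-1}\int_{\Omega_\ep}\int_{\R^3}\zeta_x\,(v\cdot\nabla x(z))f\,dv\,dz,
\]
for any $x$ farther than $\ep$ from the endpoints of $I$. It does not depend on $x$, and it vanishes in a closed tube. Since $\int vm\,dv=0$, we have $|J(f)|\le C[f]$.

Consider sequences $\ep_i\to0$, $s_i\to s$, and $x_i\to x_0$. To \emph{recenter at} $x_i$, we move the origin to $\ep_i^{-1}\mathbf c(x_i)$, use the frame at $x_i$ as the basis for $z$ and $v$, and replace $f_i$ by
\[
\tilde f_i=f_i-n_{f_i}(x_i)m .
\]
Along subsequences, the recentered domains converge to $\R\times R(x_0)D$ or to a capped half tube. The second case occurs only when $x_0$ is an endpoint. Because $\mathbf c$ is embedded, $|x(z)-x(z')|\le C\ep\br{z-z'}$. So if $[f_i]\le C$, then $|\tilde f_i|\le C\br zw$, and every weak limit of $\tilde f_i$ has bounded oscillation.

The next result turns the local information in the Liouville theorem into an ODE along the whole tube.

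\begin{prop}[The slow limit]\label{p:slow}
Let $\ep_i\to0$ and $s_i\to s$. Let $f_i\in\bD_0$ satisfy $[f_i]\le C$. Suppose that $N_i=\ep_in_{f_i}\to N$ uniformly and that $J(f_i)\to j$.

Suppose further that for each $x_0\in I$ there are a number $\varrho(x_0)>0$ and a source $\sigma(x_0)$, as in the definition of $G$, with the following properties. The source vanishes when $x_0$ is an endpoint. For every sequence $x_i\to x_0$, the function $\tilde f_i$ solves \eqref{fr} with constants $(\varrho(x_0),T_s(x_0))$ and tempered data $(g_i,b_i)\rightharpoonup(\sigma(x_0),0)$.

Then the following hold, with $G$ and $\kappa$ evaluated at these constants.
\begin{enumerate}
\item $N_i\to N$ in $C^1(I)$, and $-\kappa N'+J(G\sigma)=j$.
\item Every weak limit of $\tilde f_i$ has the form $am+N'(x_0)(z_1m-G(v_1m))+G\sigma$. On a capped half tube it is $am$.
\item Suppose that $N=0$ and that, for every sequence $x_i\to x_0$, the data tend to zero locally uniformly. Then $[f_i]\to0$.
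\end{enumerate}
\end{prop}
\begin{proof}
Let $x_i\to x_0$, and pass to any subsequence along which the domains converge and $\tilde f_i\rightharpoonup\tilde f$. By Proposition~\ref{p:comp}, $\tilde f$ solves the frozen problem with data $(\sigma(x_0),0)$. It has bounded oscillation and flux $j$. So it has the form given in Proposition~\ref{p:liou}, with slope
\[
\alpha(x_0)=(J(G\sigma)-j)/\kappa .
\]
In the capped case this formula gives $\alpha(x_0)=0$, as it should, because $\sigma(x_0)=0$ and $j=0$.

Since $n_m=1$, we have $N_i'(x_i)=\ep_in_{\tilde f_i}'(x_i)$. On a straight tube, $(x(z)-x_i)/\ep_i\to z_1$ locally uniformly. Weak convergence then gives
\[
N_i'(x_i)\to\frac{d}{dr}\Big|_{r=0}\frac{\int\int\zeta(z_1-r)\tilde f\,dv\,dz}{\int\zeta(z_1-r)\,dz}=\alpha(x_0).
\]
In the capped case $\tilde f=am$, and the same computation gives the limit $0$. The limit does not depend on the subsequence. Thus $N_i'(x_i)\to\alpha(x_0)$ whenever $x_i\to x_0$. As $I$ is compact, $N_i'\to\alpha$ uniformly. This proves the first two items.

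Under the hypotheses of the third item, $\sigma=0$ and $N_i\to0$ in $C^1$. Every weak limit of $\tilde f_i$ is then $am$, and $a=0$ because $n_{\tilde f_i}(x_i)=0$. By Proposition~\ref{p:comp}, $\tilde f_i\to0$ locally uniformly. Moreover
\[
f_i-n_{f_i}m=\tilde f_i-\ep_i^{-1}\big(N_i(x(z))-N_i(x_i)\big)m,
\]
so this function also tends to zero on bounded sets of the recentered domains. Now choose $x_i$ to be the slow coordinate of the center of a unit ball on which at least half of $\|f_i-n_{f_i}m\|$ is attained. Every subsequence has a further subsequence along which $x_i$ converges. Hence $\|f_i-n_{f_i}m\|\to0$.
\end{proof}

When we apply this proposition, $\tilde f_i$ will satisfy
\begin{equation}\label{unfr}
v\cdot\nabla\tilde f_i-2\varrho_iQ(m,\tilde f_i)=g_i',\qquad \tilde f_i|_{\gamma_-}-W_{s_i}\Gamma\tilde f_i=b_i',
\end{equation}
with numbers $\varrho_i\to\varrho(x_0)$. Freezing $\varrho_i$, $m$, and $W_{s_i}$ at $x_0$ changes the data by tempered terms that tend to zero locally uniformly. So it suffices to check the hypotheses for $(g_i',b_i')$. We will also use that $\ep_i^{-1}v\cdot\nabla m$ is bounded in $\bY$ and tends locally uniformly to $v_1\partial_xm$, evaluated at $x_0$.

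\subsection{A priori estimates}

We first show that every solution near $M_s$ is described by the Reynolds equation.

\begin{prop}[Nonlinear estimates]\label{p:nl}
There is $C>0$ such that the following hold for all sufficiently small $c_0>0$. Call $F$ \emph{admissible} if it solves \eqref{B} in $\Omega_\ep$ with temperature $T_s$ and $\|F-M_s\|\le c_0$.
\begin{enumerate}
\item If $\ep$ is small and $F$ is admissible, then $[F]\le C\ep$.
\item Let $F_i$ be admissible, with $\ep_i\to0$ and $s_i\to s$. Then
\[
n_{F_i}\to\rho_s\ \text{ in }C^1(I),\qquad \ep_i^{-1}J(F_i)\to j_s,\qquad \|F_i-M_{s_i}\|\to0 .
\]
\item In the setting of the second item, recenter at $x_i\to x_0$. Then $Q(\ep_i^{-1}\tilde F_i,m)\rightharpoonup Q(F_1,m)$, where $F_1$ is given by \eqref{F1} for $(\rho_s,T_s)$ at $x_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $F_i$ solve \eqref{B}, and let $f_i=F_i/\lambda_i$ with $\lambda_i>0$. Since $Q(m,m)=0$ and $m$ satisfies the boundary condition, \eqref{unfr} holds with
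\begin{equation}\label{gi}
\varrho_i=n_{F_i}(x_i),\qquad g_i'=\lambda_iQ(\tilde f_i,\tilde f_i)-\frac{\varrho_i}{\lambda_i}\,v\cdot\nabla m,\qquad b_i'=0 .
\end{equation}

\emph{Step 1 -- The bound on $[F]$:} If the first item fails, there are solutions $F_i$ with $\ep_i\to0$, $s_i\to s$, and $\|F_i-M_{s_i}\|\to0$, such that $\lambda_i=[F_i]$ satisfies $\lambda_i/\ep_i\to\infty$. We have $[M_{s_i}]\le C\ep_i$, so $\lambda_i\to0$ by \eqref{norm}. Also $n_{F_i}\to\rho_s$ uniformly, and so $N_i=\ep_in_{F_i}/\lambda_i\to0$.

The data \eqref{gi} are tempered and tend to zero locally uniformly. After passing to a subsequence along which $J(f_i)$ converges, the third item of Proposition~\ref{p:slow} gives $[f_i]\to0$. This contradicts $[f_i]=1$.

\emph{Step 2 -- Identification of the limit:} Now take $\lambda_i=\ep_i$. By Step 1, $[f_i]\le C$. So along a subsequence, $N_i=n_{F_i}$ converges uniformly to some $\varrho$, and $J(f_i)\to j$. If $c_0$ is small, then $\varrho>0$. By \eqref{gi}, Proposition~\ref{p:slow} applies with $\sigma=-\varrho\,v_1\partial_xm$. This source vanishes at endpoints, since $T$ is constant near them.

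By \eqref{scale}, the resulting ODE is $\cJ(x,\varrho,\varrho')=j$. The mass constraint in \eqref{B} passes to the limit and gives the one in \eqref{Re}. For a closed tube, $j=0$. By Proposition~\ref{p:ode}, $(\varrho,j)=(\rho_s,j_s)$, so the whole sequence converges. Together with $\|F_i-n_{F_i}m\|\le C\ep_i$, this proves the second item.

By Proposition~\ref{p:slow} and \eqref{scale}, every weak limit of $\ep_i^{-1}\tilde F_i$ is $F_1+(a+\rho_s'(x_0)z_1)m$. This includes the capped case, since $\rho_s'$ and $F_1$ vanish at endpoints. The third item follows because $Q(m,m)=0$.
\end{proof}

We can now estimate the linearization. This is where the terms that are too large to be perturbative pass into the ODE.

\begin{prop}[Linear estimate]\label{p:linest}
There is $C>0$ such that the following holds for small $\ep$. If $F$ and $F'$ are admissible for the same $s$ and $P=\frac12(F+F')$, then
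\[
[f]\le C\|\cL_{P,s}f\|_{\bZ}\qquad\text{for all }f\in\bD_0\text{ with }\int_{\Omega_\ep}\int_{\R^3} f=0 .
\]
\end{prop}
\begin{proof}
Otherwise there are sequences with $\ep_i\to0$, $s_i\to s$, $[f_i]=1$, and $\cL_{P_i,s_i}f_i=(g^i,b^i)\to0$ in $\bZ$. After passing to a subsequence, $N_i=\ep_in_{f_i}\to N$ uniformly and $J(f_i)\to j$. The function $\ep_if_i=N_im+O(\ep_i)$ has zero total mass, so $\int_IR^2N=0$.

Recenter at $x_i\to x_0$, and write $P_i=\varrho_im+\ep_iH_i$ with $\varrho_i=n_{P_i}(x_i)$. By Proposition~\ref{p:nl},
\[
\varrho_i\to\rho_s(x_0),\qquad |H_i|\le C\br zw,\qquad Q(H_i,m)\rightharpoonup Q(F_1,m).
\]
Substituting $f_i=\ep_i^{-1}N_i(x_i)m+\tilde f_i$, we find that \eqref{unfr} holds with $b_i'=b^i$ and
\begin{equation}\label{glin}
g_i'=g^i+2\ep_iQ(H_i,\tilde f_i)+N_i(x_i)\big(-\ep_i^{-1}v\cdot\nabla m+2Q(H_i,m)\big).
\end{equation}
So Proposition~\ref{p:slow} applies with $\sigma=N(-v_1\partial_xm+2Q(F_1,m))$, which vanishes at endpoints. By \eqref{dJ}, its ODE is
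\[
-\kappa N'+\partial_\rho\cJ(x,\rho_s,\rho_s')\,N=j .
\]
Lemma~\ref{l:sign} gives $N=0$. Then $N_i(x_i)\to0$, so \eqref{glin} tends to zero locally uniformly for every sequence $x_i\to x_0$. The third item of Proposition~\ref{p:slow} gives $[f_i]\to0$, a contradiction.
\end{proof}

\section{Analysis of steady flows}\label{s:ex}

\subsection{Existence}

With the uniform estimates in hand, we fix $\ep$ and continue the solution from the isothermal wall.

\begin{prop}[Existence and local uniqueness]\label{p:ex}
For small $\ep$ and every $s\in[0,1]$, there is exactly one admissible solution.
\end{prop}
\begin{proof}
Take $\ep$ so small that Proposition~\ref{p:linest} applies and that every admissible solution satisfies $\|F-M_s\|\le c_0/2$. The latter is possible by the second item of Proposition~\ref{p:nl}.

If $F$ and $F'$ are admissible, then $f=F-F'$ has zero mass and $\cL_{P,s}f=0$ with $P=\frac12(F+F')$. Hence $f=0$, which proves uniqueness.

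Let $\bD_{00}$ be the subspace of $\bD_0$ of zero total mass. Call $s$ \emph{good} if there is an admissible solution $F$ for which $\cL_{F,s}:\bD_{00}\to\bZ_0$ is bijective. The value $s=0$ is good, with $F=\bar\rho\mu$, by Proposition~\ref{p:fred}.

Suppose that $s$ is good. By Proposition~\ref{p:linest}, \eqref{norm}, and the equation, the inverse of $\cL_{F,s}$ has norm at most a constant $C_\ep$ that does not depend on $s$. For $f\in\bD_{00}$, the function $F+f$ solves \eqref{B} at the parameter $s'$ if and only if
\[
f=\cL_{F,s}^{-1}\big(Q(f,f),\ (W_{s'}-W_s)\Gamma(F+f)\big).
\]
The pair on the right belongs to $\bZ_0$. If $|s'-s|\le\eta$, with $\eta>0$ small depending on $\ep$ but not on $s$, then the right side is a contraction on a ball of radius $O(C_\ep\eta)$ in $\bD_{00}$. After decreasing $\eta$, the fixed point satisfies $\|F+f-M_{s'}\|\le c_0$. Moreover $\cL_{F+f,s'}$ is then a small perturbation of $\cL_{F,s}$, so it is bijective. Thus $s'$ is good. Finitely many such steps cover $[0,1]$.
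\end{proof}

\subsection{Positivity}

Closeness to a Maxwellian in a polynomially weighted norm gives no sign at large velocities. We obtain the sign from the equation.

\begin{prop}[Positivity]\label{p:pos}
If $c_0$ is small enough, then every admissible solution is nonnegative.
\end{prop}
\begin{proof}
Take $V$ from Lemma~\ref{l:coll}, valid for all the temperatures that occur. For small $c_0$ we have $F>0$ when $|v|\le V$. We also have $\Gamma F>0$, so the inflow is positive, and $\nu(F)\ge(1-Cc_0)\nu(M_s)$.

Write $F=F_+-F_-$, and let $a=\|F_-\|$. Then $F_+\le M_s+c_0w$ and $F_-\le aw$. For $|v|\ge V$, Lemma~\ref{l:coll} gives
\[
v\cdot\nabla F+\nu(F)F=Q^+(F,F)\ge-2Q^+(F_+,F_-)\ge-a\big(\tfrac12\nu(M_s)+Cc_0\br v\big)w\ge-\tfrac23a\,\nu(F)w .
\]
Integrating along characteristics from the wall yields $F\ge-\frac23aw$ for $|v|\ge V$. Hence $a\le\frac23a$, and so $a=0$.
\end{proof}

\subsection{Conclusions}\label{s:concl}

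It remains to collect the results above.

\begin{proof}[Proof of Theorem~\ref{main}]
The solution $(\rho,j)$ is given by Proposition~\ref{p:ode} with $s=1$. Choose $c_0$ small enough for Propositions~\ref{p:nl} and~\ref{p:pos}. The first item is Proposition~\ref{p:ex}, and the second is Proposition~\ref{p:pos}. The last two items follow from Proposition~\ref{p:nl}, with $\rho_\ep=n_{F_\ep}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:law}]
Since $k>5$ and $\|F_\ep-M\|\to0$, the pressure converges uniformly to $p=\rho T$. The ODE is \eqref{Re2} with $j=0$. By Proposition~\ref{p:ode}, $\rho/\bar\rho$ is bounded above and below independently of $\bar\rho$. By \eqref{coef}, $\beta(R\rho)$ therefore tends uniformly to $\frac12$ as $\bar\rho\to0$ and to $0$ as $\bar\rho\to\infty$. Integrating the ODE over $[0,\ell]$ gives the two limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pump}]
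The assertion on the sign is \eqref{jid}. Let $\Theta=\int_{\{T'>0\}}(\log T)'>0$. Choose compact sets $I_\pm\subset\{\pm T'>0\}$ such that the integral of $|(\log T)'|$ outside $I_+\cup I_-$ is at most $\Theta/(8+8\sup|\beta|)$. For small $\eta>0$, choose a smooth positive $R$ equal to $\eta$ on $I_+$ and to $1/\eta$ on $I_-$.

The bounds on $\rho$ in Proposition~\ref{p:ode} do not depend on $R$. So as $\eta\to0$, \eqref{coef} gives $\beta(R\rho)\to\frac12$ uniformly on $I_+$ and $\beta(R\rho)\to0$ uniformly on $I_-$. Hence
\[
\liminf_{\eta\to0}\int_I\beta(R\rho)(\log T)'\,dx\ge\tfrac12\cdot\tfrac78\Theta-\tfrac18\Theta>0 .
\]
Thus $j>0$ for some fixed $\eta$. The fourth item of Theorem~\ref{main} gives the bound on $J(F_\ep)$.
\end{proof}

\end{document}
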